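\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\Hy}{\mathbb H}
\newcommand{\dH}{d_{\mathbb H}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Hull}{Hull}

\begin{document}

\title[Singular Yamabe metrics of bounded geometry]
{The singular sets of fractional Yamabe metrics of bounded geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the closed sets $\Sigma\subset\Sn$ for which the fractional Yamabe equation of order $2\gamma\in(0,n)$ has a solution comparable to $\dist(\cdot,\Sigma)^{-(n-2\gamma)/2}$. They are the sets with at least two points and Assouad dimension less than $(n-2\gamma)/2$. For $\gamma=1$ this characterizes the domains of the sphere that carry a complete conformal metric with constant positive scalar curvature and bounded curvature. The proof has two steps. The first is a Lyapunov--Schmidt reduction whose estimates do not depend on the number of bubbles. The second is a variational problem for bubble towers in which the number of bubbles is one of the unknowns.
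\end{abstract}

\maketitle

\centerline{AMS subject classification: 35J61, 35R11, 53C18, 28A80}

\section{Introduction}

Let $0<\gamma<n/2$, and set
$$a=\frac{n-2\gamma}{2},\qquad \beta=\frac{n+2\gamma}{n-2\gamma}.$$
Given a nonempty closed set $\Sigma\subset\Sn$, with distance function $d_\Sigma$, we study the problem
\begin{equation}\label{problem}
\left\{\begin{aligned}
&P_\gamma u=u^\beta\quad\text{in }\Sn\setminus\Sigma,\\
&C^{-1}d_\Sigma^{-a}\le u\le C\,d_\Sigma^{-a}\quad\text{for some }C\geq1.
\end{aligned}\right.
\end{equation}
Here $P_\gamma$ is the conformal fractional Laplacian of the round sphere, normalized by $P_\gamma1=1$. Stereographic projection turns it into a multiple of $(-\Delta_{\R^n})^\gamma$. We put $u=+\infty$ on $\Sigma$ and understand the equation in the integral form
\begin{equation}\label{integral}
u=G(u^\beta),\qquad Gf(x)=P_\gamma^{-1}f(x)=c_{n,\gamma}\int_{\Sn}\frac{f(y)}{|x-y|^{2a}}\,dy.
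\end{equation}
For $\gamma\le1$ our results hold equally for the pointwise equation; see Remark \ref{rem:pde}.

Geometrically, the first line of \eqref{problem} says that $g_u=u^{2/a}g_{\Sn}$ has constant positive fractional curvature $Q_\gamma$. This is the scalar curvature if $\gamma=1$ and Branson's $Q$-curvature if $\gamma=2$. The second line implies that $g_u$ is complete and has \emph{bounded geometry}: its injectivity radius is positive, and its curvature is bounded together with all covariant derivatives. The rate $d_\Sigma^{-a}$ is that of every metric lifted from a compact quotient of $\Sn\setminus\Sigma$. For $\gamma\le1$ it is also the rate at every non-removable isolated singularity \cite{CGS,CJSX}.

The question of which sets can occur goes back to Schoen and Yau \cite{SY}. They proved that if a domain of $\Sn$ has a complete conformal metric with nonnegative scalar curvature and bounded curvature, then its complement has Hausdorff dimension at most $(n-2)/2$. A fractional counterpart is in \cite{GMS}.

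In the converse direction, for $\gamma=1$, Schoen \cite{S} constructed solutions that are singular on any finite set with at least two points, and on certain sets of Cantor type. Smooth submanifolds were treated by Mazzeo and Smale \cite{MS} and by Mazzeo and Pacard \cite{MP1,MP2}. Limit sets of convex cocompact Kleinian groups are covered by Nayatani's theorem \cite{N} and the solution of the Yamabe problem on the quotient. For $0<\gamma<1$, finite sets were treated by Ao, DelaTorre, Gonz\'alez and Wei \cite{ADGW}, and smooth submanifolds in \cite{ACDFGW}. See \cite{AWY,HS} for higher orders. For $\gamma=1$, the recent preprints \cite{LZ} and \cite{CM} study, respectively, complements of more general closed sets and isolated singularities on general manifolds. To our knowledge, solutions with the two-sided bound in \eqref{problem} were known only for sets with a special structure, and in \cite{ADGW} it is expected that existence results will need such a structure.

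We show that only the size of $\Sigma$ matters. Recall that the \emph{Assouad dimension} $\dim_A\Sigma$ is the infimum of the numbers $\delta>0$ for which there is $K$ such that
\begin{equation}\label{cover}
\Sigma\cap B(x,r')\ \text{is covered by at most } K(r'/r)^\delta\text{ balls of radius }r
\end{equation}
for all $x$ and all $0<r\le r'$.

\begin{teo}\label{main}
Let $0<\gamma<n/2$ and let $\Sigma\subset\Sn$ be closed and nonempty. Problem \eqref{problem} has a solution if and only if $\Sigma$ has at least two points and
$$\dim_A\Sigma<\frac{n-2\gamma}{2}.$$
If $\Sigma$ satisfies \eqref{cover} with $0<\delta<a$, the constant $C$ in \eqref{problem} can be taken to depend only on $n,\gamma,\delta,K$ and $\diam\Sigma$.
\end{teo}

For scalar curvature this gives a sharp form of the theorem of Schoen and Yau, together with its converse.

\begin{teo}\label{scalar}
Let $n\geq3$ and let $\Omega\subset\Sn$ be a domain whose complement has at least two points. The following are equivalent:
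\begin{itemize}
\item[(i)] $\Omega$ has a complete conformal metric with Ricci curvature bounded below and scalar curvature between two positive constants;
\item[(ii)] $\Omega$ has a complete conformal metric with constant positive scalar curvature and bounded geometry;
\item[(iii)] $\dim_A(\Sn\setminus\Omega)<(n-2)/2$.
\end{itemize}
\end{teo}

Theorem \ref{main} applies to every Ahlfors regular set of dimension in $(0,a)$, and to finite unions of compact Lipschitz submanifolds of dimension less than $a$, which may intersect or have boundary. For finite sets it recovers the existence theorems of \cite{S,ADGW}, with neck sizes controlled by the constants in \eqref{cover} and not by the number of points. The obstruction is already visible for countable sets. A copy of $\{0,1,\frac12,\frac13,\dots\}$ on a great circle has Assouad dimension one, so its complement satisfies (ii) exactly when $n\geq5$. Likewise, the complete metrics of \cite{P}, which are singular along submanifolds of dimension $(n-2)/2$, cannot be replaced by metrics of bounded curvature.

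Let us describe the construction. As in \cite{S,ADGW}, the solution is close to an infinite sum of bubbles. We regard a bubble as a point of the hyperbolic space bounded by $\Sn$, so that a bubble tower is a sequence of points on a geodesic. The lower bound in \eqref{problem} holds if every point of every geodesic with endpoints in $\Sigma$ is at bounded distance from a bubble. We therefore cannot add towers one after another with neck sizes tending to zero. Instead we select a family of complete geodesics that are far from each other, in the spirit of the dipole metrics of \cite{MPU}, and put a tower on each. These towers may miss long necks that separate a small piece of $\Sigma$ from the rest. We fill those necks with much weaker towers.

The main difficulty is that a tower may feel the others at infinitely many scales. The forces are small, but their effect on the neck size can accumulate, and there is no symmetry to cancel it. For this reason we do not try to solve the Toda type system of \cite{ADGW} near a prescribed configuration. We maximize the reduced interaction energy in the directions normal to the geodesics and subtract a fixed amount for each bubble. Then we minimize over the positions \emph{and the number} of the bubbles. A minimizer has no large gap, because inserting a bubble would lower the energy. It has no small gap, because removing a bubble would do so.

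This requires an expansion in which the error at each bubble is small relative to the interaction of that bubble, however many others there are. Expansions for a fixed number of bubbles go back to Bahri \cite{B}. We split the equation into a system with one equation per bubble, a device used in \cite{dPMPP}. Comparisons between the energies of $k$ and $k+1$ bumps appear, for subcritical equations, in \cite{CPS,AWZ}. The use of minimizers to control a chain of particles is familiar from the Frenkel--Kontorova model \cite{AL}.

Section \ref{sec2} contains the basic facts on bubbles and on sets satisfying \eqref{cover}. The reduction is carried out in Sections \ref{sec3} and \ref{sec4}. In Section \ref{sec5} we choose the axes of the towers, and in Section \ref{sec6} we prove the two theorems. The interaction of two bubbles is computed in the Appendix.

\section{Bubbles and thin sets}\label{sec2}

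Distances on $\Sn\subset\R^{n+1}$ are Euclidean, and integrals are taken with respect to the uniform probability measure. The operator $G$ is symmetric, and compact on $C(\Sn)$ and on $L^1(\Sn)$. On spherical harmonics of degree $l$ it is multiplication by $\prod_{j=0}^{l-1}\frac{a+j}{a+2\gamma+j}$. Hence
\begin{equation}\label{kernel}
\ker(1-\beta G)=\{\text{linear functions}\},
\end{equation}
which is the non-degeneracy of the bubble \cite{DdPS}.

\subsection{Bubbles as points of hyperbolic space}
For $z=(z_0,\vec z\,)\in\R\times\R^{n+1}$ write $\langle z,z'\rangle=z_0z_0'-\vec z\cdot\vec z\,'$. Let
$$\Hy=\{z:\ \langle z,z\rangle=1,\ z_0>0\},\qquad \cosh\dH(z,z')=\langle z,z'\rangle,\qquad o=(1,0).$$
A dot denotes the Riemannian product of tangent vectors. Near $z\in\Hy$ we use the coordinates
$$z[\xi]=\sqrt{1+\xi\cdot\xi}\;z+\xi,\qquad \xi\in T_z\Hy.$$
We identify $x\in\Sn$ with the null vector $(1,x)$. The \emph{bubble} at $z$ is
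$$w_z(x)=\langle z,x\rangle^{-a}.$$
It satisfies $G(w_z^\beta)=w_z$, $\int w_z^{\beta+1}=1$ and $w_{z'}\le e^{a\dH(z,z')}w_z$. If $z=(\cosh t,\omega_z\sinh t)$ with $t\ge0$, $\omega_z\in\Sn$, and $\lambda_z=e^{-t}$, then
\begin{equation}\label{shape}
\langle z,x\rangle\asymp\frac{\lambda_z^2+|x-\omega_z|^2}{\lambda_z}.
\end{equation}

An isometry $g$ of $\Hy$ acts on $\Sn$ as a M\"obius transformation. It acts on conformal factors by $u\mapsto|Dg|^a\,u\circ g$, and on right hand sides by $f\mapsto|Dg|^{a\beta}f\circ g$. These actions are intertwined by $G$, preserve $\int uf$, and take $w_{gz}$ to $w_z$. To work \emph{in the frame of $z$} means to apply an isometry that moves $z$ to $o$, so that $w_z$ becomes the constant $1$. Subsets of $\Sn$ are moved accordingly.

The \emph{interaction} of two bubbles is $q(z,z')=\int w_z^\beta w_{z'}$. It is symmetric, and by Lemma \ref{lem:q} there is $\kappa=\kappa(n,\gamma)>0$ with
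\begin{equation}\label{qsize}
\kappa\,e^{-a\dH(z,z')}\le q(z,z')\le\kappa^{-1}e^{-a\dH(z,z')}.
\end{equation}

The geodesic with endpoints $y\neq y'$ in $\Sn$ is $z(t)=(e^ty+e^{-t}y')/|y-y'|$. Direct computation gives
\begin{equation}\label{geod}
z_0(t)\langle z(t),y\rangle\le1\ \text{ for }t\geq0,\qquad
\max_t w_{z(t)}(x)=\Big(\frac{|y-y'|}{|x-y||x-y'|}\Big)^a .
\end{equation}
For $F\subset\Sn$, let $\Hull F$ be the union of the geodesics with both endpoints in $F$.

\subsection{Thin sets}
Fix $\delta\in(0,a)$. We also fix exponents $\tau,b,\alpha,s,m$ with
\begin{equation}\label{exponents}
\begin{gathered}
\delta/a<\tau<1,\qquad b=\tau a,\qquad \alpha=2\gamma\tau,\qquad s=\beta-(\beta-1)\tau,\\
1<m\le\min\{s,2\},\qquad 2am+\alpha<n.
\end{gathered}
\end{equation}
Such an $m$ exists because $s>1$ and $2a+\alpha<n$. Note that $\delta<b<a$ and $\alpha<2\gamma<n-a<n-\delta$.

\begin{definition}
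A closed set $F\subset\Sn$ is $K$-\emph{thin} if each of its M\"obius images satisfies \eqref{cover}.
\end{definition}

The next lemma is a quantitative form of the invariance of the Assouad dimension under inversions \cite{Lu}.

\begin{lemma}\label{lem:mobius}
A closed set satisfying \eqref{cover} is $CK$-thin, with $C=C(n,\delta)$.
\end{lemma}

\begin{proof}
A M\"obius transformation of $\Sn$ is an orthogonal map, or an orthogonal map composed with an inversion of $\R^{n+1}$. Since \eqref{cover} is invariant under similarities, it suffices to consider the image $F'$ of a subset of $\R^{n+1}\setminus\{0\}$ under $x\mapsto x/|x|^2$. On each annulus $A_j=\{2^j\le|x|\le2^{j+1}\}$ this map is uniformly bi-Lipschitz up to a dilation. So $F'\cap A_j$ satisfies \eqref{cover} with constant $CK$. A ball of radius $r'$ either meets at most three annuli or lies in $B(0,3r')$. In the second case its intersection with $F'$ is covered by $B(0,r)$ and by
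$$\sum_{r/2\le2^j\le3r'}CK(2^j/r)^\delta\le CK(r'/r)^\delta$$
further balls of radius $r$.
\end{proof}

Until the end of Section \ref{sec4}, constants depend only on $n,\gamma,K$ and the fixed exponents.

\begin{lemma}\label{lem:thin}
Let $F$ be $K$-thin. Let $Z\subset\Hy$ be a set whose points are at mutual distance at least $1$ and within distance $K$ of $\Hull F$. Then, in every frame:
\begin{itemize}
\item[(a)] $\int_{B(x,r)}d_F^{-\theta}\le C_\theta\, r^{n-\theta}$ for $0\le\theta<n-\delta$, and $\max d_F\geq c>0$;
\item[(b)] $d_F(\omega_z)\le C\lambda_z$ for all $z\in Z$;
\item[(c)] $\sum_{z\in Z}w_z^\tau\le Cd_F^{-b}$ and $\sum_{z\in Z}e^{-b\,\dH(o,z)}\le C$.
\end{itemize}
\end{lemma}

\begin{proof}
For $t\le r$, the set $B(x,r)\cap\{d_F\le t\}$ has measure at most $C(r/t)^\delta t^n$. This gives (a). By \eqref{geod}, each $z\in Z$ satisfies $z_0\langle z,y\rangle\le e^{2K}$ for some $y\in F$. Now (b) follows from \eqref{shape}.

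Fix $x\notin F$ and put $r_z=\lambda_z+|x-\omega_z|$. By \eqref{shape} and (b),
\begin{equation}\label{rz}
w_z(x)\asymp(\lambda_z/r_z^2)^a,\qquad r_z\geq c\,d_F(x).
\end{equation}
The points with $\lambda_z\asymp\lambda$ and with $\omega_z$ in a given ball of radius $C\lambda$ lie in a set of bounded hyperbolic diameter, so there are boundedly many of them in $Z$. By (b) and \eqref{cover}, at most $C(r/\lambda)^\delta$ points of $Z$ have $\lambda_z\asymp\lambda$ and $r_z\le r$. Summing over dyadic $\lambda$ and $r$, we get
$$\sum_zw_z(x)^\tau\le C\sum_{r\geq cd_F(x)}r^{-b}\sum_{\lambda\le r}(\lambda/r)^{b-\delta}\le Cd_F(x)^{-b}.$$
Similarly $\sum_z\lambda_z^b\le C\sum_{\lambda\le1}\lambda^{b-\delta}\le C$.
\end{proof}

Since $\tau<1$ and the frame is arbitrary, (c) implies that
\begin{equation}\label{tail}
\sum_{z\in Z}w_z\le Cd_F^{-a},\qquad
\sum_{z\in Z,\ \dH(p,z)\geq t}q(p,z)\le Ce^{-(a-b)t}
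\end{equation}
for all $p\in\Hy$ and $t\geq0$. From (a) and \eqref{exponents}, summing over dyadic annuli, we also obtain
\begin{equation}\label{morrey}
\sup_{x\in\Sn}\int|x-y|^{-2am}\,d_F(y)^{-\alpha}\,dy\le C.
\end{equation}

\section{Perturbation of a sum of bubbles}\label{sec3}

\begin{definition}
$\cZ(K,L)$ is the family of finite sets $Z=\{z_i\}\subset\Hy$ whose points are at mutual distance greater than $L$, and at distance less than $K$ from $\Hull F$ for some $K$-thin set $F=F(Z)$.
\end{definition}

For $Z\in\cZ(K,L)$ write
$$w_i=w_{z_i},\qquad \bar u=\sum_iw_i,\qquad q_{ij}=q(z_i,z_j),\qquad P_i=\sum_{j\neq i}q_{ij}.$$
We assume that $L$ is large and put $\eta=e^{-(m-1)(a-b)L}$. By \eqref{tail}, $P_i\le P_i^{m-1}\le C\eta$.

In expressions such as $\nabla w_i$, the derivative is taken with respect to $z_i$. Thus $G(\nabla(w_i^\beta))=\nabla w_i$. We use the partition of unity
$$\theta_i=\frac{w_i^s}{\sum_jw_j^s}.$$
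We look for continuous functions $\phi_i$ and vectors $c_i$ such that $u=\sum_i(w_i+\phi_i)$ satisfies, for every $i$,
\begin{equation}\label{system}
w_i+\phi_i=G(\theta_iu^\beta)+c_i\cdot\nabla w_i,\qquad \int(u-\bar u)\,\nabla(w_i^\beta)=0.
\end{equation}
Adding the first equations gives
\begin{equation}\label{projected}
u=G(u^\beta)+\sum_ic_i\cdot\nabla w_i.
\end{equation}

We will obtain derivative bounds from Cauchy's inequalities, so we allow complex parameters. Replace $z_i$ by $z_i[\zeta_i]$, where $\zeta_i\in T_{z_i}\Hy\otimes\mathbb C$ and $|\zeta_i|<r_0$. Then $\nabla$ means $\partial/\partial\zeta_i$. A superscript $0$ refers to $\zeta=0$, and $q_{ij}$, $P_i$ and the frames always refer to $\zeta=0$. In the frame of $z_i$ we have $w_i=(\sqrt{1+\zeta_i\cdot\zeta_i}-\zeta_i\cdot x)^{-a}$. Hence, in every frame,
$$w_i=(1+O(r_0))\,w_i^0,\qquad |\nabla w_i|+|\nabla^2w_i|\le Cw_i^0.$$
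For complex valued $\Phi=(\phi_i,c_i)_i$ we set
$$\|\Phi\|=\max_i\big(\|\phi_i/w_i^0\|_\infty+|c_i|\big).$$
If $\|\Phi\|<r_0$, then $u=(1+O(r_0))\bar u^0$ and $\sum_jw_j^s=(1+O(r_0))\sum_j(w_j^0)^s$. So for small $r_0=r_0(n,\gamma,s)$ all terms of \eqref{system} are well defined and holomorphic in $(\zeta,\Phi)$.

\begin{proposition}\label{prop:LS}
There is $r\in(0,r_0/2)$ with the following property. If $L$ is large, $Z\in\cZ(K,L)$ and $\max_i|\zeta_i|<r_0$, then \eqref{system} has exactly one solution with $\|\Phi\|\le r$. It is holomorphic in $\zeta$, real for real $\zeta$, and satisfies $\|\Phi\|\le C\eta$. No constant depends on the number of points of $Z$.
\end{proposition}

We first rewrite the system. Define
\begin{align*}
\mathbb L_i(\phi,c)&=\Big(\phi-\beta G(w_i^{\beta-1}\phi)-c\cdot\nabla w_i,\ \int\phi\,\nabla(w_i^\beta)\Big),\\
N_i&=\theta_iu^\beta-w_i^\beta-\beta w_i^{\beta-1}\phi_i .
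\end{align*}
Then \eqref{system} reads
\begin{equation}\label{fixed}
\mathbb L_i(\phi_i,c_i)=\Big(GN_i,\ -\sum_{j\neq i}\int\phi_j\,\nabla(w_i^\beta)\Big).
\end{equation}
Work in the frame of $z_i$. By \eqref{kernel} and the Fredholm alternative, $\mathbb L_i$ is invertible on $C(\Sn)\times\mathbb C^{n+1}$ and on $L^1(\Sn)\times\mathbb C^{n+1}$ when $\zeta_i=0$. We fix $r_0$ so small that this remains true, with uniform bounds, for $|\zeta_i|<r_0$.

\begin{lemma}\label{lem:N}
Let $\|\Phi\|<r_0$ and $h_i=\sum_{j\neq i}(w_j+\phi_j)$. In the frame of $z_i$ we have $|N_i|\le Cd_F^{-\alpha}$, and
\begin{align}
\|GN_i\|_\infty&\le C\big(\|\phi_i\|_\infty^2+P_i^{m-1}\big),\label{Nsup}\\
\|N_i-\beta w_i^{\beta-1}h_i\|_{1}&\le C\big(\|\phi_i\|_\infty\|\phi_i\|_1+P_i^m\big).\label{None}
\end{align}
\end{lemma}

\begin{proof}
Since $s+(\beta-1)\tau=\beta$, H\"older's inequality gives
$$(\bar u^0)^\beta\le\Big(\sum_j(w_j^0)^s\Big)\Big(\sum_j(w_j^0)^\tau\Big)^{\beta-1}.$$
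Now $w_i^0=1$ and $b(\beta-1)=\alpha$. So Lemma \ref{lem:thin}(c) yields $|\theta_iu^\beta|\le Cd_F^{-\alpha}$. As $d_F\le2$, we get $|N_i|\le Cd_F^{-\alpha}$.

Let $W=\sum_{j\neq i}w_j^0$, so that $\int W=P_i$ and $|h_i|\le CW$. By \eqref{shape} and \eqref{qsize}, $w_j^0(x)\le Cq_{ij}|x-\omega_{z_j}|^{-2a}$. Minkowski's inequality and \eqref{morrey} then give
\begin{equation}\label{Wm}
\int W^md_F^{-\alpha}\le CP_i^m .
\end{equation}
Where $W\le1$ we have $\theta_i=1+O(W^s)$ and
$$u^\beta=w_i^\beta+\beta w_i^{\beta-1}(\phi_i+h_i)+O(|\phi_i|^2+W^2).$$
Where $W>1$ we use $|N_i|\le Cd_F^{-\alpha}$. Since $1<m\le\min\{s,2\}$, we find that everywhere
\begin{align*}
|N_i-\beta w_i^{\beta-1}h_i|&\le C\big(|\phi_i|^2+W^md_F^{-\alpha}\big),\\
|N_i|&\le C\big(|\phi_i|^2+\min\{1,W\}\,d_F^{-\alpha}\big).
\end{align*}
The first bound and \eqref{Wm} prove \eqref{None}. Next let $m'=m/(m-1)\geq m$. By H\"older's inequality and \eqref{morrey}, every bounded function $f$ satisfies
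\begin{equation}\label{holder}
\|G(f\,d_F^{-\alpha})\|_\infty\le C\Big(\int|f|^{m'}d_F^{-\alpha}\Big)^{1/m'}.
\end{equation}
Taking $f=\min\{1,W\}$ and using \eqref{Wm}, we obtain \eqref{Nsup}.
\end{proof}

\noindent{\bf Proof of Proposition \ref{prop:LS}.}
Inverting each $\mathbb L_i$, we write \eqref{fixed} as $\Phi=\mathcal T(\Phi)$. The second entry on the right of \eqref{fixed} is $O(P_i)$. So, by \eqref{Nsup},
\begin{equation}\label{Tbound}
\|\mathcal T(\Phi)_i\|\le C\big(\|\phi_i/w_i^0\|^2_\infty+P_i^{m-1}\big),\qquad
\|\mathcal T(\Phi)\|\le C(\|\Phi\|^2+\eta).
\end{equation}
The map $\mathcal T$ is holomorphic. Cauchy's inequality gives $\|D\mathcal T\|\le C(r+\eta/r)$ on the ball $\|\Phi\|\le r$. Fix $r$ small and take $L$ so large that $\eta\le r^2$. Then $\mathcal T$ maps this ball into itself and has Lipschitz constant at most $\frac12$. The fixed point satisfies $\|\Phi\|\le2\|\mathcal T(0)\|\le C\eta$. It is the uniform limit of the iterates of $0$, which are holomorphic in $\zeta$ and real for real $\zeta$.
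\qed

\medskip

We denote by $u_Z$ the function $u$ obtained for $\zeta=0$. The system \eqref{system} does not depend on the coordinates used for the points $z_i$. By uniqueness, the solution for small real $\zeta$ is therefore the one attached to the set $\{z_i[\zeta_i]\}$. In particular $u_Z$ depends smoothly on $Z$.

\section{Estimates on the coefficients and on the reduced energy}\label{sec4}

For the solution of Proposition \ref{prop:LS}, put $f=u^\beta+\sum_jc_j\cdot\nabla(w_j^\beta)$, so that $u=Gf$. Its energy is
\begin{equation}\label{J}
J=\frac12\int fu-\frac1{\beta+1}\int u^{\beta+1}
=\frac\gamma n\int u^{\beta+1}+\frac12\sum_jc_j\cdot\int u\,\nabla(w_j^\beta).
\end{equation}
A single bubble has energy $\gamma/n$. We define the \emph{reduced interaction energy} $\cE$ and its remainder $\cR$ by
$$\cE(Z)=\frac\gamma n\,\#Z-J(Z),\qquad \cR(Z)=\cE(Z)-\sum_{i<j}q(z_i,z_j).$$
Both vanish if $Z$ has at most one point. We write $\nabla_i$ for the derivative with respect to $z_i$.

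\begin{proposition}\label{prop:energy}
If $L$ is large and $Z\in\cZ(K,L)$, then for every $i$:
\begin{itemize}
\item[(a)] $|\nabla_i\cR|+\sum_j|\nabla_j\nabla_i\cR|\le C\eta P_i$;
\item[(b)] if $\nabla_i\cE=0$, then $|c_i|\le C\sum_{j\neq i}q_{ij}|c_j|$;
\item[(c)] $|\cE(Z)-\cE(Z\setminus\{z_i\})-P_i|\le C\eta P_i$.
\end{itemize}
\end{proposition}

\begin{proof}
In the first two steps $\zeta$ is complex, with $\max_j|\zeta_j|<r_0$, and we use the frame of $z_i$.

\medskip
\noindent\emph{Step 1: The coefficients.}
The $L^1$ bound for $\mathbb L_i^{-1}$ and \eqref{None} give
$$\|\phi_i\|_1+|c_i|\le C(\eta\|\phi_i\|_1+P_i).$$
Hence $\|\phi_i\|_1+|c_i|\le CP_i$. We insert this in \eqref{None} and use $|\phi_j|\le C\eta w_j^0$ to get
$$\Big\|N_i-\beta w_i^{\beta-1}\sum_{j\neq i}w_j\Big\|_1\le C\eta P_i .$$
Multiply the first equation of \eqref{fixed} by $\nabla(w_i^\beta)$ and integrate. The terms with $\phi_i$ on the left cancel, because $G(\nabla(w_i^\beta))=\nabla w_i$. Therefore
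\begin{equation}\label{ci}
-A_ic_i=\int N_i\nabla w_i=\nabla_i\sum_{j\neq i}\int w_i^\beta w_j+O(\eta P_i).
\end{equation}
Here $A_i=\beta\int w_i^{\beta-1}\nabla w_i\otimes\nabla w_i$ is symmetric. At $\zeta=0$ it is a fixed positive multiple of the identity.

\medskip
\noindent\emph{Step 2: Derivatives of the energy.}
Since $G$ is symmetric,
$$\nabla_iJ=\int(f-u^\beta)\nabla_iu=\sum_j\int\big(c_j\cdot\nabla(w_j^\beta)\big)\nabla_iu .$$
Differentiate the orthogonality conditions in \eqref{system}. For $j\neq i$ this gives
$$\int\nabla(w_j^\beta)\otimes\nabla_iu=\int\nabla(w_j^\beta)\otimes\nabla w_i=O(q_{ij}),$$
and for $j=i$ it gives
$$\int\nabla(w_i^\beta)\otimes\nabla_iu=A_i-\int(u-\bar u)\nabla^2(w_i^\beta)=A_i+O(\eta).$$
Thus
$$\nabla_iJ=(A_i+O(\eta))c_i+\sum_{j\neq i}O(q_{ij})c_j,$$
which proves (b).

Recall that $|c_i|\le CP_i$ and $|c_j|\le C\eta$. Together with \eqref{ci}, the last formula shows that $|\nabla_i\cR|\le C\eta P_i$ on the whole set $\max_j|\zeta_j|<r_0$. By Cauchy's inequality, at $\zeta=0$,
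$$\Big|\sum_jv_j\cdot\nabla_j\nabla_i\cR\Big|\le C\eta P_i\qquad\text{whenever }\max_j|v_j|\le1 .$$
Choosing the $v_j$ suitably for each component of $\nabla_i\cR$ gives (a).

\medskip
\noindent\emph{Step 3: Moving a bubble to infinity.}
We may assume that $Z'=Z\setminus\{z_i\}$ is nonempty. In the frame of $z_i$, Lemma \ref{lem:thin}(a) provides $y\in\Sn$ with $d_F(y)\geq c$. Let
$$z(t)=(\cosh t,y\sinh t),\qquad Z_t=Z'\cup\{z(t)\},\qquad t\geq0.$$
For $j\neq i$ we have $\lambda_{z_j}<e^{-L}$. So $|\omega_{z_j}-y|\geq c/2$ by Lemma \ref{lem:thin}(b), and consequently
$$\dH(z(t),z_j)\geq\dH(z_i,z_j)+t-C .$$
A geodesic from a point of $F$ to $y$ passes at bounded distance from $o$, and hence from every $z(t)$. The set $F'=F\cup\{y\}$ is $(K+1)$-thin. Therefore $Z_t\in\cZ(K',L-C)$ for all $t\geq0$, where $K'$ is a constant. For large $L$ everything proved so far applies to this larger family, and by uniqueness it produces the same solutions on $\cZ(K,L)$. Part (a) gives
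$$\Big|\frac d{dt}\cR(Z_t)\Big|\le C\eta\,e^{-at}P_i .$$
So (c) follows once we show that $\cR(Z_t)\to\cR(Z')$, or equivalently $J(Z_t)\to J(Z')+\gamma/n$. In this limit $Z'$ is fixed.

Let $\Phi^*$ be the solution of \eqref{system} for $Z'$, extended by $(\phi_i,c_i)=(0,0)$. Let $\mathcal T_t$ be the contraction attached to $Z_t$. The $i$-th component of $\mathcal T_t(\Phi^*)$ tends to $0$ by \eqref{Tbound}. For $j\neq i$, the function $N_j$ computed from $Z_t$ and $\Phi^*$ is bounded by $Cd_{F'}^{-\alpha}$. Away from $y$ it converges pointwise to the function $N_j$ of $Z'$. By \eqref{holder} and dominated convergence, $GN_j$ converges uniformly. Thus $\|\mathcal T_t(\Phi^*)-\Phi^*\|\to0$, and the fixed point $\Phi_t$ of $\mathcal T_t$ satisfies $\|\Phi_t-\Phi^*\|\to0$.

It follows that $c_i\to0$, that the other coefficients converge to those of $Z'$, and that $u_{Z_t}-u_{Z'}-w_{z(t)}\to0$ in $L^{\beta+1}$. The function $u_{Z'}$ is bounded and $\int w_{z(t)}^\beta\to0$, so
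$$\int u_{Z_t}^{\beta+1}\to\int u_{Z'}^{\beta+1}+1.$$
The second formula in \eqref{J} now gives $J(Z_t)\to J(Z')+\gamma/n$.
\end{proof}

\section{The axes of the bubble towers}\label{sec5}

We next construct the set on which the bubbles will lie. The dimension of $\Sigma$ plays no role here.

\begin{proposition}\label{prop:axes}
There is an absolute constant $C_0$, and for every $R\geq1$ a number $D=D(R)$, such that the following holds. Let $\Sigma\subsetneq\Sn$ be closed, with at least two points. Then there is a family of \emph{axes} in $\Hy$, each of which is either a complete geodesic (a \emph{line}) or a closed geodesic segment or ray (a \emph{link}), such that:
\begin{itemize}
\item[(a)] distinct axes are at distance at least $R$, and every point of an axis is within $C_0$ of $\Hull\Sigma$;
\item[(b)] if $p$ lies on a link and $p'$ on another axis, then the unit vector at $p$ pointing to $p'$ has component at most $2e^{-R}$ normal to the link;
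\item[(c)] every endpoint in $\Hy$ of a link is within $D$ of a line;
\item[(d)] every point of $\Hull\Sigma$ is within $D$ of an axis.
\end{itemize}
\end{proposition}

\begin{proof}
We use the upper half-space model $\R^n\times(0,\infty)$, with $\Sigma\subset\R^n$ compact and of diameter $1$. The geodesic with endpoints $x,y$ is at Hausdorff distance at most an absolute constant $C_0$ from $\{x,y\}\times(0,|x-y|]$.

\medskip
\noindent\emph{Step 1: The lines.}
For $k=0,1,2,\dots$ in turn, consider the geodesics with endpoints $x,y\in\Sigma$ such that $2^{-k-1}<|x-y|\le2^{-k}$. Add a maximal collection of them, subject to all chosen geodesics being at mutual distance at least $R$. The chosen geodesics are the lines. We claim that
\begin{equation}\label{top}
(x,|x-y|)\ \text{is within } C(R)\text{ of a line, for all }x\neq y\text{ in }\Sigma .
\end{equation}
Let $2^{-k-1}<|x-y|\le2^{-k}$. By maximality, the geodesic from $x$ to $y$ comes within $R$ of a line whose endpoints satisfy $|x'-y'|>2^{-k-1}$. So a point of $\{x,y\}\times(0,2^{-k}]$ is within $R+2C_0$ of a point above $x'$, say. This forces $|x-x'|\le C(R)2^{-k}$. The point $(x',2^{-k-1})$ is then within $C(R)$ of $(x,|x-y|)$ and within $C_0$ of the line. This proves \eqref{top}.

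\medskip
\noindent\emph{Step 2: The links.}
Let $M=2e^R$. For a nonempty set $E\subsetneq\Sigma$ put
$$r_-(E)=\diam E,\qquad r_+(E)=\dist(E,\Sigma\setminus E).$$
Call $E$ an \emph{island} if $r_+(E)>M^2r_-(E)$. Two islands are disjoint or nested: if they meet, the one with the smaller diameter is contained in the other. If $E'\subsetneq E$, then $r_+(E')\le r_-(E)$.

Call an island \emph{crossed} if some line has exactly one endpoint in it. For each island $E$ that is not crossed, choose $x_E\in E$ and define the link
$$I_E=\{(x_E,h):\ h>0,\ \ Mr_-(E)\le h\le r_+(E)/M\}.$$
It lies within $C_0$ of the geodesic from $x_E$ to any point of $\Sigma\setminus E$.

We claim that no other axis meets the half-shell
$$\{z:\ 2r_-(E)<|z-(x_E,0)|<r_+(E)\}.$$
A line has both endpoints in $E$ or both outside $E$, so for lines this follows from the convexity of hyperbolic half-spaces. Consider another link $I_{E'}$.
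\begin{itemize}
\item If $E'\cap E=\emptyset$, then $|x_{E'}-x_E|\geq r_+(E)$.
\item If $E'\supsetneq E$, then all heights on $I_{E'}$ are at least $r_-(E')\geq r_+(E)$.
\item If $E'\subsetneq E$, then $|x_{E'}-x_E|$ and all heights on $I_{E'}$ are at most $r_-(E)$.
\end{itemize}
This proves the claim. Each hemisphere bounding the shell is orthogonal to the geodesic containing $I_E$, and is at distance at least $\log(M/2)=R$ from $I_E$. So (a) holds. A hyperbolic half-space at distance $t$ from a point is seen from it within an angle $\vartheta$ of the perpendicular, where $\sin\vartheta=1/\cosh t$. So (b) holds.

There are $y,y'\in\Sigma$ with $r_+(E)\le|x_E-y|\le2r_+(E)$ and $r_-(E)/2\le|x_E-y'|\le r_-(E)$. Hence (c) follows from \eqref{top}.

\medskip
\noindent\emph{Step 3: Proof of \textup{(d)}.}
It suffices to consider a point $(x,h)$ with $x,y\in\Sigma$ and $0<h\le|x-y|$. If some $y'\in\Sigma$ satisfies $h/(4M)\le|x-y'|\le4Mh$, we use \eqref{top}. Otherwise $E=\Sigma\cap B(x,h/(4M))$ omits $y$, and it has $r_-(E)\le h/(2M)$ and $r_+(E)\geq2Mh$. So it is an island, and $(x',h)$ is within distance $1$ of $(x,h)$ for every $x'\in E$. If $E$ is not crossed, then $(x_E,h)\in I_E$. If $E$ is crossed by a line with endpoint $x'\in E$, then $(x',h)$ is within $C_0$ of that line.
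\end{proof}

\section{Proof of the main theorems}\label{sec6}

\subsection{Existence}
Let $\Sigma$ have at least two points and satisfy \eqref{cover} with $0<\delta<a$. By Lemma \ref{lem:mobius} we may enlarge $K$ so that $\Sigma$ is $K$-thin and $K>C_0+1$. We will choose constants in the order
$$r_1,\quad \varepsilon,\quad \ell,\quad \mu_1,\quad \ell_1,\quad R,\quad \mu_2,\quad \ell_2 .$$
They depend only on $n,\gamma,\delta,K$.

Take the axes of Proposition \ref{prop:axes}. A \emph{configuration} is a finite set $T=\{p_i\}$ of points on the axes, at mutual distance at least $\ell$. For $p\in\Hy$ let
$$P(p,T)=\sum_{p'\in T\setminus\{p\}}q(p,p').$$
Let $\xi_i\in T_{p_i}\Hy$ be normal to the axis through $p_i$, with $|\xi_i|\le r_1\le\frac14$. Then $Z(T,\xi)=\{p_i[\xi_i]\}$ belongs to $\cZ(K,\ell-1)$. Define
$$\widehat\cE(T)=\max_\xi\ \cE(Z(T,\xi)).$$
Let $\nu_{ij}$ be the unit vector at $p_i$ pointing to $p_j$, and let $\nu_{ij}^\perp$ be its component normal to the axis.

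\begin{lemma}\label{lem:normal}
One can choose $r_1,\varepsilon>0$ such that the following holds for all large $\ell$, independently of $R$.
\begin{itemize}
\item[(a)] For every configuration $T$ and every $p\in T$,
$$\tfrac12P(p,T)\le\widehat\cE(T)-\widehat\cE(T\setminus\{p\})\le2P(p,T).$$
\item[(b)] Suppose that $\#T\geq2$ and that
\begin{equation}\label{aligned}
\sum_{j\neq i}q(p_i,p_j)\,|\nu_{ij}^\perp|\le\varepsilon P(p_i,T)\quad\text{for all }i.
\end{equation}
Then the maximum defining $\widehat\cE(T)$ is attained at a unique $\xi$. There $|\xi_i|<r_1$ for all $i$, and the Hessian in $\xi$ is negative definite.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:q}, if $r_1$ is small and $\ell$ is large, the displacements $\xi$ change each interaction by a factor close to $1$. So by Proposition \ref{prop:energy}(c), the inequalities in (a) hold for $\cE$ at each fixed $\xi$. They therefore hold for the maxima.

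To prove (b), write $q_{ij}=q(p_i,p_j)$ and $P_i=P(p_i,T)$. Take $\ell$ so large that $C\eta\le\varepsilon$ in Proposition \ref{prop:energy}, and that Lemma \ref{lem:q} gives
$$q(p_i[\xi_i],p_j[\xi_j])=q_{ij}\big(\psi(\xi_i,\nu_{ij}^\perp)\,\psi(\xi_j,\nu_{ji}^\perp)+O(\varepsilon)\big)\quad\text{in }C^2 ,$$
where $\psi(\xi,\nu)=(\sqrt{1+|\xi|^2}-\xi\cdot\nu)^{-a}$. For $|\xi|\le r_1$ and $|\nu|\le1$ we have
$$\psi=1+O(r_1),\qquad \partial_\xi\psi=-a\xi+O(r_1^2+|\nu|),\qquad \partial^2_\xi\psi=-aI+O(r_1+|\nu|).$$
Summing over $j$, and using \eqref{aligned} and Proposition \ref{prop:energy}(a), we obtain
\begin{align*}
\partial_{\xi_i}\cE&=P_i\big(-a\xi_i+O(r_1^2+\varepsilon)\big),\\
\partial^2_{\xi_i}\cE&=P_i\big(-aI+O(r_1+\varepsilon)\big),\\
\sum_{j\neq i}|\partial_{\xi_j}\partial_{\xi_i}\cE|&=P_i\,O(r_1+\varepsilon).
\end{align*}
Choose $r_1$ small and $\varepsilon=r_1^2$. By the first line, $\xi_i\cdot\partial_{\xi_i}\cE<0$ when $|\xi_i|=r_1$, so every maximum is interior. By the other two lines and the symmetry of the Hessian,
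$$\partial^2_\xi\cE(v,v)\le-\frac a2\sum_iP_i|v_i|^2 .$$
Thus $\cE$ is strictly concave in $\xi$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}: sufficiency.}

\noindent\emph{Step 1: The remaining constants.}
Fix $r_1$, $\varepsilon$ and $\ell$ as in Lemma \ref{lem:normal}, with $\ell$ also large enough for \eqref{half} and \eqref{comparable} below. Those conditions do not involve $R$. By \eqref{tail}, for each $\mu>0$ there is $\ell(\mu)\geq\ell$, independent of $R$, such that
\begin{equation}\label{gap}
P(p,T)<\mu/2\quad\text{whenever }\dH(p,T)\geq\ell(\mu).
\end{equation}
With $\kappa$ as in \eqref{qsize}, put
$$\mu_1=\tfrac14\kappa\,e^{-a\ell},\qquad \ell_1=\ell(\mu_1).$$
Choose $R>4\ell_1$ so large that
\begin{equation}\label{Rchoice}
2e^{-R}\le\varepsilon,\qquad Ce^{-(a-b)R}\le\varepsilon\kappa\,e^{-4a\ell_1},
\end{equation}
where $C$ is the constant in \eqref{tail}. This fixes the axes and $D=D(R)$. Finally put
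$$\mu_2=\tfrac14\kappa\,e^{-a(D+\ell_1)}\le\mu_1,\qquad \ell_2=\ell(\mu_2).$$
Write $\mu(p)=\mu_1$ if $p$ lies on a line, and $\mu(p)=\mu_2$ if $p$ lies on a link.

\medskip
\noindent\emph{Step 2: The variational problem.}
Let $B_\rho$ be the closed ball in $\Hy$ of radius $\rho$ about $o$, where $\rho>2D+10\ell_1$ is large. Keep the finitely many axes that meet $B_\rho$, and truncate them by intersecting with $B_{2\rho}$. Each truncated line has length at least $2\rho$, and there is at least one.

Call a configuration $T$ \emph{admissible} if it lies on the truncated axes and cuts each truncated line into intervals of length at most $4\ell_1$. Admissible configurations exist. Their cardinality is bounded in terms of $\rho$, and those of a given cardinality form a compact set. Hence
$$\mathcal F(T)=\widehat\cE(T)-\sum_{p\in T}\mu(p)$$
attains its minimum among all admissible configurations.

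Every admissible $T$ satisfies \eqref{aligned}. Indeed, $\nu_{ij}^\perp=0$ if $p_i$ and $p_j$ lie on the same axis. If $p_i$ lies on a link, the other terms are controlled by Proposition \ref{prop:axes}(b) and \eqref{Rchoice}. If $p_i$ lies on a line, it has a neighbour within distance $4\ell_1$, so $P(p_i,T)\geq\kappa e^{-4a\ell_1}$. The other axes contribute at most $Ce^{-(a-b)R}$ by \eqref{tail}, and we use \eqref{Rchoice} again.

\medskip
\noindent\emph{Step 3: The constraints are not active.}
Let $T$ be a minimizer. Suppose that a point $p$ of a truncated axis satisfies $\dH(p,T)\geq\ell(\mu(p))$. Then $T\cup\{p\}$ is admissible. By Lemma \ref{lem:normal}(a) and \eqref{gap},
$$\mathcal F(T\cup\{p\})-\mathcal F(T)\le2P(p,T)-\mu(p)<0,$$
which is impossible. Thus
\begin{equation}\label{dense}
\dH(\cdot,T)<\ell_1\ \text{on truncated lines},\qquad \dH(\cdot,T)<\ell_2\ \text{on truncated links}.
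\end{equation}
Since $R>\ell_1$, it follows that $T$ cuts each truncated line into intervals of length less than $2\ell_1$. So $T\setminus\{p\}$ is admissible for every $p\in T$. Minimality and Lemma \ref{lem:normal}(a) now give
\begin{equation}\label{sparse}
P(p,T)\le2\mu(p)\quad\text{for all }p\in T .
\end{equation}

No two points of $T$ are at distance exactly $\ell$, since their interaction would be at least $4\mu_1$. Moreover, no $p\in T\cap B_{\rho/2}$ is an endpoint of a link. Otherwise, by Proposition \ref{prop:axes}(c) and \eqref{dense}, a point of $T$ on a line would lie within $D+\ell_1$ of $p$. This would give $P(p,T)\geq4\mu_2$, contrary to \eqref{sparse}.

Hence each $p_i\in T\cap B_{\rho/2}$ can slide a little along its axis in both directions, and the configuration remains admissible. Let $\xi$ be the maximizer of Lemma \ref{lem:normal}(b), and let $Z=Z(T,\xi)=\{z_i\}$. By that lemma and the implicit function theorem, $\widehat\cE$ is differentiable under sliding. Its derivative is that of $\cE$ with $\xi_i$ transported in parallel, and it vanishes because $T$ is a minimizer. Also $\partial_{\xi_i}\cE=0$. The position on the axis and $\xi_i$ are local coordinates on $\Hy$, so
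\begin{equation}\label{critical}
\nabla_i\cE(Z)=0\quad\text{whenever }p_i\in B_{\rho/2}.
\end{equation}

\medskip
\noindent\emph{Step 4: The coefficients tend to zero.}
Let $u_\rho=u_Z$, with coefficients $c_i$. Put $\sigma=(a-b)/2$ and
$$\Theta=\max_i|c_i|\,e^{-\sigma\dH(o,z_i)}.$$
If $p_i\in B_{\rho/2}$, then \eqref{critical}, Proposition \ref{prop:energy}(b) and Lemma \ref{lem:thin}(c) give
\begin{equation}\label{half}
|c_i|\,e^{-\sigma\dH(o,z_i)}\le C\Theta\sum_{j\neq i}e^{-(a-\sigma)\dH(z_i,z_j)}\le Ce^{-\sigma\ell}\,\Theta\le\tfrac12\Theta .
\end{equation}
So either $\Theta=0$, or the maximum is attained at an index with $p_i\notin B_{\rho/2}$. The $c_i$ are bounded, hence $\Theta\le Ce^{-\sigma\rho/2}$. By \eqref{rz},
\begin{equation}\label{vanish}
\Big|\sum_ic_i\cdot\nabla w_i\Big|\le C\Theta\,d_\Sigma^{-2a}\sum_ie^{-(a-\sigma)\dH(o,z_i)}\le Ce^{-\sigma\rho/2}d_\Sigma^{-2a}.
\end{equation}

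\medskip
\noindent\emph{Step 5: Passage to the limit.}
By Proposition \ref{prop:LS} and \eqref{tail},
\begin{equation}\label{comparable}
\tfrac12\sum_iw_i\le u_\rho\le2\sum_iw_i\le Cd_\Sigma^{-a}.
\end{equation}
Since $a\beta=n-a<n-\delta$, the function $d_\Sigma^{-a\beta}$ is integrable by Lemma \ref{lem:thin}(a). Therefore the functions $G(u_\rho^\beta)$ are bounded and equicontinuous on compact subsets of $\Sn\setminus\Sigma$. By \eqref{projected} and \eqref{vanish}, along a sequence $\rho\to\infty$ the functions $u_\rho$ converge there locally uniformly to some $u\le Cd_\Sigma^{-a}$. Dominated convergence gives $u=G(u^\beta)$ in $\Sn\setminus\Sigma$.

Finally fix $x\notin\Sigma$. Let $y\in\Sigma$ be a nearest point, and take $y'\in\Sigma$ with $|y-y'|\geq\frac12\diam\Sigma$. By \eqref{geod}, some $z\in\Hull\Sigma$ satisfies $w_z(x)\geq(\diam\Sigma/(4d_\Sigma(x)))^a$. By Proposition \ref{prop:axes}(d) and \eqref{dense}, for all large $\rho$ some $z_i$ lies within $D'=D+\ell_1+\ell_2+1$ of $z$. Hence
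$$u(x)\geq\frac12e^{-aD'}\Big(\frac{\diam\Sigma}{4}\Big)^ad_\Sigma(x)^{-a}.$$
This bound also gives $G(u^\beta)=+\infty$ on $\Sigma$. So $u$ solves \eqref{problem}, with a constant of the stated form.
\qed

\begin{remark}\label{rem:reg}
Every solution of \eqref{problem} is smooth off $\Sigma$, with $|D^ku|\le C_kd_\Sigma^{-a-k}$. To see this, let $r=d_\Sigma(x)/2$. The contribution to \eqref{integral} from outside $B(x,r)$ has $k$-th derivatives bounded by $C_kr^{-k}u(x)$ in $B(x,r/2)$. After rescaling $B(x,r)$ to unit size, $r^au$ lies between two positive constants, and the usual bootstrap for Riesz potentials applies. Thus $g_u$ is uniformly equivalent to the Euclidean metric on the rescaled balls, with uniform bounds on all derivatives. So it is complete and has bounded geometry.
\end{remark}

\subsection{Necessity}
The bound on the dimension holds for supersolutions as well. The argument combines a standard mass estimate with the self-improvement of Aikawa's integral condition, for which see \cite{KZ,LT}.

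\begin{proposition}\label{prop:nec}
Let $u:\Sn\to(0,+\infty]$ be measurable and not identically $+\infty$. Suppose that $u\geq G(u^\beta)$ and $u\geq c\,d_\Sigma^{-a}$ for some $c>0$. Then $\dim_A\Sigma<a$.
\end{proposition}

\begin{proof}
The measure $\nu=u^\beta dx$ is finite. On a ball $B$ of radius $r\le2$ we have $u\geq cr^{-2a}\nu(B)$. Raising this to the power $\beta$ and integrating over $B$ gives
\begin{equation}\label{mass}
\nu(B)\le Cr^a .
\end{equation}
Since $u^\beta\geq c\,d_\Sigma^{a-n}$, the set $B\cap\{d_\Sigma<\vartheta r\}$ has volume at most $C\vartheta^{n-a}r^n$. Fix $\vartheta\in(0,1)$ so that this is at most half the volume of $B$. If $B$ is centered on $\Sigma$, then $d_\Sigma\le r$ in $B$, and so
\begin{equation}\label{mass2}
\nu(B\cap\{d_\Sigma\geq\vartheta r\})\geq cr^a .
\end{equation}

Let $E=\Sigma\cap B(x,r')$ with $r'\le2$. For $r\le r'$, let $E_r$ be the open $r$-neighbourhood of $E$, and let $N(r)$ be the cardinality of a maximal $2r$-separated subset of $E$. By \eqref{mass} and \eqref{mass2},
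$$\nu(E_r)\le CN(r)r^a,\qquad \nu(E_r\setminus E_{\vartheta r})\geq cN(r)r^a .$$
Hence $\nu(E_{\vartheta r})\le(1-c')\nu(E_r)$ for some $c'>0$. Iterating, we find $\sigma\in(0,a)$ such that
$$N(r)r^a\le C\nu(E_r)\le C(r/r')^{\sigma}\nu(E_{r'})\le C(r/r')^\sigma(r')^a .$$
This gives \eqref{cover} with $\delta=a-\sigma$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}: necessity.}
In view of Proposition \ref{prop:nec}, we only have to exclude the case where $\Sigma$ is one point. Stereographic projection from that point turns a solution into a positive, locally bounded solution of $v=c\,|x|^{-2a}*v^\beta$ on $\R^n$. Every such solution is a standard bubble \cite{CLO,Li}. So $u$ is bounded on $\Sn$, which contradicts \eqref{problem}.
\qed

\begin{remark}\label{rem:pde}
Let $\gamma\le1$. Let $u>0$ be smooth in $\Sn\setminus\Sigma$ and tend to infinity at $\Sigma$, with $P_\gamma u\geq u^\beta$ pointwise there. If $\gamma<1$, assume $u\in L^1(\Sn)$, so that $P_\gamma u$ is defined and $\Sigma$ has measure zero. Let $f=f_0+k\mathbf 1_\Sigma$, where $k>0$, $f_0\in C_c^\infty(\Sn\setminus\Sigma)$ and $0\le f_0\le u^\beta$. By the maximum principle $u-Gf$ has no negative minimum. Taking the supremum over such $f$ gives $u\geq G(u^\beta)$, so Proposition \ref{prop:nec} applies. Pointwise solutions with exactly one singular point are excluded by the classification of entire solutions in $\R^n$ \cite{CGS,JLX}.
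\end{remark}

\noindent{\bf Proof of Theorem \ref{scalar}.}
Here $\gamma=1$ and $\Sigma=\Sn\setminus\Omega$. Theorem \ref{main} and Remark \ref{rem:reg} show that (iii) implies (ii). Clearly (ii) implies (i).

Assume (i), and write the metric as $g=u^{2/a}g_{\Sn}$. We derive a lower bound for $u$ by the method of \cite{SY}. Project stereographically from a point $y'\in\Sigma$, so that $g=v^{2/a}|dX|^2$. The function $1/v$ is a positive solution of
$$\Delta_g(1/v)=\tfrac{n-2}{4(n-1)}R_g\,(1/v).$$
The metric $g$ is complete, its Ricci curvature is bounded below, and $R_g$ is bounded. So the Harnack inequality holds for this equation on all geodesic balls of radius $1$, with a uniform constant \cite{SC}. Thus $v\le Cv(X)$ on the closed unit $g$-ball about any point $X$, and this ball is a compact subset of $\Omega$. A Euclidean segment from $X$ of length less than $(Cv(X))^{-1/a}$ cannot leave the ball. Therefore $v(X)\geq c|X-Y|^{-a}$ for every $Y$ in the image of $\Sigma\setminus\{y'\}$. On the sphere this reads
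$$u(x)\geq c\Big(\frac{|y-y'|}{|x-y||x-y'|}\Big)^a\qquad\text{for all }y,y'\in\Sigma .$$
Taking $y$ nearest to $x$ and $|y-y'|\geq\frac12\diam\Sigma$, we get $u\geq c\,d_\Sigma^{-a}$. Since $R_g$ is bounded below by a positive constant, a constant multiple of $u$ satisfies $P_1u\geq u^\beta$ in $\Omega$. Remark \ref{rem:pde} and Proposition \ref{prop:nec} now give (iii).
\qed

\section{Appendix}

Here we compute the interaction of two bubbles. For $\gamma=1$ the leading term is in \cite{B}; see also the appendix of \cite{ADGW}. Recall that $\psi(\xi,\nu)=(\sqrt{1+|\xi|^2}-\xi\cdot\nu)^{-a}$.

\begin{lemma}\label{lem:q}
The interaction $q(p,p')$ depends only on $t=\dH(p,p')$, and it satisfies \eqref{qsize}. Let $\nu\in T_p\Hy$ and $\nu'\in T_{p'}\Hy$ be the unit vectors pointing to $p'$ and to $p$. Then
$$\frac{q(p[\xi],p'[\xi'])}{q(p,p')}-\psi(\xi,\nu)\,\psi(\xi',\nu')\longrightarrow0\quad\text{in }C^2(\{|\xi|,|\xi'|\le1\})$$
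as $t\to\infty$.
\end{lemma}

\begin{proof}
In the frame of $p$ we see that $q(p,p')=Q(\langle p,p'\rangle)$, where
$$X^aQ(X)=\int_{\Sn}\big(1-x_1\sqrt{1-X^{-2}}\big)^{-a}dx .$$
For large complex $X$ with $|\arg X|\le\pi/8$ we have $|1-X^{-2}|<1$. The integrand is then dominated by $(1-|x_1|)^{-a}$, which is integrable because $2a<n$. So $X^aQ(X)$ tends to the positive number $\int(1-x_1)^{-a}dx$ in this sector. This proves \eqref{qsize}. By Cauchy's inequalities, $Q(XY)/Q(X)\to Y^{-a}$ in $C^2_{\rm loc}(0,\infty)$ as $X\to+\infty$.

Next, $p'=p\cosh t+\nu\sinh t$ and $\nu'=-(p\sinh t+\nu\cosh t)$. Therefore
$$\langle\xi,p'\rangle=-(\xi\cdot\nu)\sinh t,\qquad \langle p,\xi'\rangle=-(\xi'\cdot\nu')\sinh t,$$
and $\langle\xi,\xi'\rangle-(\xi\cdot\nu)(\xi'\cdot\nu')\cosh t$ is a bilinear form of norm at most $1$. It follows that, in $C^2$,
$$\frac{\langle p[\xi],p'[\xi']\rangle}{\cosh t}=\big(\sqrt{1+|\xi|^2}-\xi\cdot\nu\big)\big(\sqrt{1+|\xi'|^2}-\xi'\cdot\nu'\big)+O(e^{-t}).$$
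Combining the two limits proves the lemma.
\end{proof}

\end{document}
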